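\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sss{\mathbf{s}}
\newcommand\eps{\varepsilon}
\newcommand\Eu{\chi_{\rm top}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}
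\DeclareMathOperator\ord{ord}
\DeclareMathOperator\val{val}
\DeclareMathOperator\dlog{dlog}
\DeclareMathOperator\rank{rank}

\begin{document}

\title{The strong monodromy conjecture for binomial ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F10, 13F65, Secondary: 14E18, 32S40, 33C70}

\begin{abstract}
For every binomial ideal in a complex polynomial ring, and more
generally for every ideal generated by products of binomials, the
Bernstein--Sato polynomial is shown to be a multiple of the denominator
of the topological zeta function.  This proves the strong topological
monodromy conjecture, with multiplicities, for these ideals, in any
number of variables and with arbitrary coefficients.  The multivariable
conjecture is proved for the same class.  The argument pairs the
Bernstein--Sato equation with an explicit hypergeometric differential
form built from the exponents of the binomials.
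\end{abstract}
\maketitle

\section{Introduction}

An ideal $I \subseteq \CC[x_1,\ldots,x_n]$ has two very different
invariants at a point~$p$.  The topological zeta function $Z_{I,p}(s)$
is a rational function read off from a resolution of singularities.  The
Bernstein--Sato polynomial $b_{I,p}(s)$ is defined by a differential
equation.  The strong monodromy conjecture, which goes back to Igusa and
in this form to Denef and Loeser \cite{DL92}, predicts that every pole
of the first is a root of the second.  In its sharpest form it says that
\begin{equation}\label{eq:smc}
  b_{I,p}(s)\, Z_{I,p}(s) \ \text{ is a polynomial.}
\end{equation}
A weaker form asks only that each pole $s_0$ give an eigenvalue
$e^{2\pi i s_0}$ of monodromy.  See \cite{Vey} for a survey, and
\cite{Mus} for the passage between ideals and hypersurfaces.

The goal of this article is to prove~(\ref{eq:smc}) for every ideal
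generated by products of binomials, at every point.  This is
Theorem~\ref{t:main}.  It covers all binomial ideals, and in particular
all toric ideals, lattice ideals, and lattice basis ideals.
Theorem~\ref{t:multi} gives the multivariable version, conjectured by
Budur \cite{Bud}, for tuples of products of binomials.  Both results
concern the topological zeta function.  The $p$-adic and motivic forms
of the conjecture are not proved here.

The starting point is the work of Dickenstein, Matusevich, and Miller
\cite{DMM}, who made the primary components of binomial ideals
\cite{ES} explicit, guided by hypergeometric systems.  They proposed
extending to binomial ideals the polyhedral descriptions of invariants,
such as multiplier ideals, that are available for monomial ideals.  Log
canonical thresholds of binomial ideals were later computed in
\cite{BE}.  The log canonical threshold gives the largest root of
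$b_{I,p}$, and the monodromy conjecture concerns what lies beyond it.

For monomial ideals, Howald, Musta\c{t}\u{a}, and Yuen proved that poles
are roots \cite{HMY}.  For binomial ideals, results have been confined
to special families.  These include maximal minors of generic matrices
with two rows \cite{LRWW} and, in the weak form, the monomial space
curves with a plane semigroup \cite{MVV}.  The weak form is also known
for ideals in two variables \cite{VPV}.  For a single polynomial, poles
are known to be roots for plane curves \cite{Loe88} (see \cite{Tan} for
tuples), for Newton nondegenerate polynomials under a nonresonance
hypothesis \cite{Loe90}, and for hyperplane arrangements
\cite{BMT,DY,Wu}.  The weak form holds for nondegenerate polynomials
with simplicial Newton polyhedron \cite{LPS}.

Binomial ideals combine two difficulties.  First, they are usually
degenerate: when the exponent vectors are linearly dependent, the zeta
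function depends on the coefficients (Example~\ref{ex:cycle}), and every
rational hyperplane arrangement occurs as a local model.  Second, a
toric resolution produces many candidate poles that are not roots, and
these must cancel (Example~\ref{ex:line}).  The proof below classifies
neither the poles nor the cancellations.

\subsection*{Overview of results}

Over $\CC$, the link between poles and roots is Bernstein's argument
\cite{Ber}: multiply the functional equation by a cutoff function and
integrate by parts.  We run this argument with absolute values replaced
by valuations.  A cutoff function becomes a smooth function of the
orders of vanishing of the binomials, somewhat as in \cite{CLD}.  The
topological zeta function is the Laplace transform of a signed measure
on the space of these orders.  Proposition~\ref{p:layers} expresses that
measure as a sum of polyhedral integrals, one for each associated prime
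of each independent set of Laurent binomials.

What is missing is an integral that extends this measure to polynomial
integrands and permits integration by parts.  We obtain one from the
intersection pairing on twisted de~Rham cohomology \cite{CM,Mat}, by
pairing with a single differential form~$\omega$
(Definition~\ref{d:omega}).  This form has three properties.  It is
logarithmic relative to $dx$, so the integral vanishes on integrands of
positive order.  Its residues reproduce the zeta function.  Finally, it
is cohomologous to a form whose poles along each hypersurface disappear
when the corresponding exponent is zero, so integration by parts leaves
no boundary terms.

The third property is where all cancellation of poles takes place.  It
rests on one fact about lattices: adjoining a vector with entry $\pm 1$
in a previously unused coordinate does not change the index of a lattice
in its saturation.  The same fact underlies the cancellations for
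$B_1$-facets of Newton polyhedra \cite{LVP,LPS}.

\section{Zeta functions and layers}\label{s:layers}

\begin{convention}\label{conv:f}
Let $X = \CC^n$ with $n \geq 1$, let $T \subset X$ be the torus, and fix
$p \in X$.  Let $I = \<g_1,\ldots,g_r\>$, where each $g_l$ is a nonzero
product of binomials, and set $g_{r+k} = x_k - p_k$ for
$1 \leq k \leq n$.  Choose finitely many polynomials $f_a$, indexed by
$a \in \cA = \{1,\ldots,n\} \sqcup E$, of the form
\[
  f_k = x_k \quad (1 \leq k \leq n), \qquad
  f_j = x^{u_j^-} - \lambda_j x^{u_j^+} \quad (j \in E),
\]
such that each of $g_1,\ldots,g_{r+n}$ is a scalar multiple of a product
$\prod_a f_a^{e_{la}}$ with $e_{la} \in \NN$.  Here
$\lambda_j \in \CC^*$, and $u_j^\pm$ are the positive and negative parts
of a nonzero vector $u_j \in \ZZ^n$.  Put
$\chi_j = \lambda_j x^{u_j}$ and $\ell_j = 1 - \chi_j$.
\end{convention}

Let $U \subset X$ be the locus where no $f_a$ vanishes.  By Hironaka's
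theorem, $U$ has a smooth projective compactification $Y$ with the
following properties.  The boundary $D = \bigcup_i D_i$ has simple
normal crossings; the inclusion $U \subset X$ extends to
$\pi : Y \to (\PP^1)^n$; and both $I$ and the maximal ideal of~$p$
become invertible on $Y_X = \pi^{-1}(X)$.  Write $\ord_i$ for the order
along~$D_i$, and set
\[
  \nu_i = 1 + \ord_i(dx), \qquad N_i = \min_{l \leq r} \ord_i(g_l),
  \qquad dx = dx_1 \wedge \cdots \wedge dx_n.
\]
For a set $\sigma$ of indices, $D_\sigma$ is the intersection of the
$D_i$ with $i \in \sigma$, and $D_\sigma^\circ$ is the set of its points
lying on no other component.  Only sets with
$D_\sigma^\circ \neq \varnothing$ are considered.  Call $\sigma$
\emph{finite} if $D_\sigma^\circ \subseteq Y_X$, and \emph{over}~$p$ if
$D_\sigma^\circ \subseteq \pi^{-1}(p)$.  Both $Y \smallsetminus Y_X$ and
$\pi^{-1}(p)$ are unions of components of~$D$.  The local topological
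zeta function is
\begin{equation}\label{eq:Z}
  Z_{I,p}(s) = \sum_{\sigma \text{ over } p} \Eu(D_\sigma^\circ)
  \prod_{i \in \sigma} \frac{1}{N_i s + \nu_i},
\end{equation}
where $\Eu$ is the Euler characteristic.  It does not depend on the
resolution \cite{DL92,VZ}.  Replacing $N_i s$ by
$\sum_{l \leq r} \ord_i(g_l)s_l$ defines the multivariable function
$Z_{g,p}(s_1,\ldots,s_r)$.

Let $V = \RR^\cA$, with coordinates $v_a$, and let $v(g_l)$ denote the
linear form $\sum_a e_{la}v_a$ on~$V$.  The cone
$C_\sigma = \RR_{\geq 0}^\sigma$ maps to $V$ by
$\tau \mapsto v(\tau)$, where $v(\tau)_a = \sum_i \tau_i \ord_i(f_a)$.
If $\sigma$ is finite and $i \in \sigma$, then $\nu_i \geq 1$ and
$\ord_i(f_a) \geq 0$ for all~$a$.  Call a smooth function $\Psi$ on~$V$
\emph{tame} if it and all its derivatives are bounded, and put
\begin{equation}\label{eq:cZ}
  \cZ(\Psi) = \sum_{\sigma \text{ finite}} \Eu(D_\sigma^\circ)
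  \int_{C_\sigma} \Psi(v(\tau))\, e^{-\<\nu,\tau\>}\, d\tau.
\end{equation}

We now compute $\cZ$ without reference to~$Y$.  A subset $B \subseteq E$
is \emph{independent} if the vectors $u_j$ for $j \in B$ are linearly
independent.  In that case let $L_B$ be the saturation of the lattice
they span, and let $d(B)$ be the index of that lattice in~$L_B$.  Give
$B^\perp = \{w \in \RR^n \mid u_j \cdot w = 0 \text{ for } j \in B\}$ the
Lebesgue measure normalized by $B^\perp \cap \ZZ^n$.  A \emph{layer}
of~$B$ is a connected component of
$\{x \in T \mid \ell_j = 0 \text{ for } j \in B\}$.  There are $d(B)$
layers, indexed by the characters of $L_B$ with
$u_j \mapsto \lambda_j^{-1}$ for $j \in B$.

Choose Laurent monomials $z_1,\ldots,z_{n-|B|}$ whose exponents give a
basis of $\ZZ^n/L_B$.  Along a layer~$C$, every $x^u$ is a constant
times a monomial in~$z$ times $\prod_{j \in B}(1-\ell_j)^{q_j}$, with
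$q_j \in \QQ$.  This embeds $\CC[T]$ in
$\CC[z^{\pm 1}] \otimes \CC[[\ell_j : j \in B]]$.

\begin{defn}\label{d:val}
For $w \in B^\perp$ and $h \in \RR_{>0}^B$, let $\val_{C,w,h}$ be the
valuation that assigns to an element of $\CC[T]$ the least weight of a
term in this expansion.  Here a monomial $x^u$ in~$z$ has weight
$u \cdot w$, and $\ell_j$ has weight~$h_j$.  Let $v_C(w,h) \in V$ be the
vector of its values on the~$f_a$.
\end{defn}

Directly from the expansion, $\val_{C,w,h}(x^u) = u \cdot w$ for
all~$u$, and
\begin{equation}\label{eq:val}
  \val_{C,w,h}(\ell_j) =
  \begin{cases}
  \min\{h_{j'} \mid j' \in B,\ q_{j'} \neq 0\}
    & \text{if } \ell_j \text{ vanishes on } C,\\
  \min(0, u_j \cdot w) & \text{otherwise},
  \end{cases}
\end{equation}
where in the first case $u_j = \sum_{j' \in B} q_{j'}u_{j'}$.  Write
$|w|$ and $|h|$ for coordinate sums, and
$\partial_B = \prod_{j \in B}\partial/\partial v_j$.

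\begin{prop}\label{p:layers}
For every tame function $\Psi$,
\[
  \cZ(\Psi) = \sum_{B,C}\ \int_{w \in B^\perp,\ w \geq 0}\
  \int_{h \in \RR_{>0}^B} (\partial_B\Psi)\big(v_C(w,h)\big)\,
  e^{-|w|-|h|}\, dh\, dw,
\]
the sum being over all independent sets $B$ and all layers $C$ of~$B$.
\end{prop}
\begin{proof}
We count arcs in two ways, as is done for hyperplane arrangements in
\cite{Mus06}.  By dominated convergence, assume that $\Psi$ has compact
support.  Use the coordinates $w_k = v_k$ and
$h_j = v_j - u_j^- \cdot w$ on~$V$, which record the orders of $x_k$
and~$\ell_j$.  Note that $\partial/\partial h_j = \partial/\partial v_j$.

Fix $\eps > 0$ and $q = e^\eps$.  Specialize the motivic measure on arcs
in~$X$ by evaluating Hodge--Deligne polynomials at
$(q^{1/2},q^{1/2})$.  A variety $W$ then has a numerical class $[W]$,
which tends to $\Eu(W)$ as $\eps \to 0$.  Let $S_\eps$ be the sum, over
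$(w,h) \in \NN^n \times \ZZ^E$, of $\Psi(\eps w,\eps h)$ times the
measure of the set of arcs with $\ord x = w$ and $\ord \ell = h$.  The
change of variables formula \cite{DL99} gives
\[
  S_\eps = q^{-n}\sum_{\sigma \text{ finite}} [D_\sigma^\circ]\,
  (q-1)^{|\sigma|} \sum_{\tau \in \ZZ_{>0}^\sigma}
  q^{-\<\nu,\tau\>}\,\Psi(v(\eps\tau)).
\]
These are Riemann sums, and $S_\eps \to \cZ(\Psi)$ as $\eps \to 0$.

Now let $\mu(w,h)$ be the measure of the set of arcs with $\ord x = w$
and $\ord \ell_j \geq h_j$ for all $j \in E$.  Summation by parts gives
\begin{equation}\label{eq:parts}
  S_\eps = \sum_{w,h} \mu(w,h)\, (\Delta\Psi)(\eps w,\eps h),
\end{equation}
where $\Delta$ is the product over $j \in E$ of the backward differences
of step~$\eps$ in~$h_j$.

Write an arc of order $w$ as $x = t^w \bar x \exp(\zeta)$, with
$\bar x \in T$ and $\zeta \in t\,\CC[[t]]^n$.  If $h_j \leq 0$, the
condition $\ord \ell_j \geq h_j$ says that $u_j \cdot w \geq h_j$.  If
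$h_j \geq 1$, it says that $u_j \cdot w = 0$, that $\ell_j(\bar x) = 0$,
and that $\ord(u_j \cdot \zeta) \geq h_j$.  Let $B$ index a basis of
maximal $h$-weight among the vectors $u_j$ with $h_j \geq 1$.  The
conditions on $\zeta$ are linear, of codimension
\[
  \sum_{e \geq 1} \rank\{u_j \mid h_j > e\} = \sum_{j \in B}(h_j - 1).
\]
The point $\bar x$ ranges over those layers of $B$ on which $\ell_j$
vanishes for every $j$ with $h_j \geq 1$.  Each layer is a torus of
dimension $n - |B|$.  A basis has maximal weight exactly when the weight
of each other vector is at most the weight of every basis vector
occurring in its expression.  Comparing with~(\ref{eq:val}), we find
that if the positive entries of $h$ are distinct, then
\begin{equation}\label{eq:mu}
  \mu(w,h) = \sum_{B,C} (1-q^{-1})^{n-|B|}\, q^{-|w|-|h_B|},
\end{equation}
summed over the pairs $(B,C)$ such that
\begin{equation}\label{eq:region}
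  w \in B^\perp, \qquad h_B > 0, \qquad
  h_j \leq \val_{C,w,h_B}(\ell_j) \ \text{ for all } j \notin B.
\end{equation}
When there are ties, $\mu(w,h)$ is a partial sum of the right side
of~(\ref{eq:mu}).  Hence ties contribute $O(\eps)$
to~(\ref{eq:parts}), and $S_\eps$ tends to the sum over $(B,C)$ of the
integrals of $(\partial_E\Psi)(w,h)\,e^{-|w|-|h_B|}$ over the regions
given by~(\ref{eq:region}) and $w \geq 0$.  Integrating out the
variables $h_j$ with $j \notin B$ gives the result.
\end{proof}

\section{A hypergeometric form and its two representatives}\label{s:form}

Let $R = \CC[\alpha_a : a \in \cA]$.  This ring acts on smooth functions
on~$V$ by $\alpha_a = -\partial/\partial v_a$.  Its variables are also
the exponents of the multivalued function $F = \prod_a f_a^{\alpha_a}$,
and we write $\dlog F = \sum_a \alpha_a \dlog f_a$.  Two elements of
$\Omega^n(U) \otimes R$ are \emph{cohomologous} if their difference is
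$d\beta - \dlog F \wedge \beta$ for some
$\beta \in \Omega^{n-1}(U) \otimes R$.

\begin{defn}\label{d:omega}
For $j \in E$, let
\[
  Q_j = -\frac{\alpha_j\chi_j}{\ell_j^2}
      = -\frac{\alpha_j\lambda_j\, x^{u_j^+ + u_j^-}}{f_j^2}.
\]
Define
\[
  Q = \sum_{B \text{ independent}} d(B)^2 \prod_{j \in B} Q_j
  \qquad\text{and}\qquad
  \omega = \frac{Q\, dx}{(x_1 \cdots x_n)^2}.
\]
The empty set contributes the term $1$ to~$Q$.
\end{defn}

A \emph{corner} of $Y$ is a point $y$ lying on $n$ components of~$D$.
We write $\sigma(y)$ for the set of components through any point~$y$,
and $t_i$ for a local equation of~$D_i$.

\begin{prop}\label{p:log}
The product $\omega \cdot dx$ is a section of
$\Omega_Y^n(\log D)^{\otimes 2} \otimes R$.  For a corner~$y$, let
$r_y \in R$ be its value at~$y$ in the frame
$\big(\bigwedge_i \dlog t_i\big)^{\otimes 2}$.  Then for every tame~$\Psi$,
\[
  \sum_{\text{\rm corners } y \in Y_X}\ \int_{C_{\sigma(y)}}
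  (r_y\Psi)(v(\tau))\, e^{-\<\nu,\tau\>}\, d\tau = \cZ(\Psi).
\]
\end{prop}
\begin{proof}
For an independent set $B$, let $\eta_B$ be the wedge product of the
forms $\dlog \ell_j$ for $j \in B$ and
$\dlog z_1,\ldots,\dlog z_{n-|B|}$.  Define $\eta_B'$ in the same way,
with $\ell_j' = 1 - \chi_j^{-1}$ in place of~$\ell_j$.  Both forms are
logarithmic on~$Y$, because they are built from units on~$U$.  We have
\[
  \dlog \ell_j = -\frac{\chi_j}{\ell_j}\dlog\chi_j, \qquad
  \dlog \ell_j' = -\frac{1}{\ell_j}\dlog\chi_j,
\]
and the exponents of the $\chi_j$ and the $z$'s have determinant
$\pm d(B)$.  Therefore
\[
  \omega \cdot dx = \sum_B \Big(\prod_{j \in B}(-\alpha_j)\Big)\,
  \eta_B \cdot \eta_B'.
\]
This proves the first claim.  The coefficient in parentheses acts on
$\Psi$ as $\partial_B$, so it remains to compare each summand with the
corresponding terms of Proposition~\ref{p:layers}.

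The residue of $\eta_B$ at a corner~$y$ is the determinant of the matrix
of orders of its $n$ units along the components through~$y$, and
likewise for~$\eta_B'$.  Suppose that both residues are nonzero.  Let
$\tau \in C_{\sigma(y)}$ have $\QQ$-linearly independent coordinates,
and let $\val_\tau$ be the monomial valuation at~$y$ with these weights.
For $j \in B$, both $\val_\tau(\ell_j)$ and $\val_\tau(\ell_j')$ are
nonzero.  This forces $\val_\tau(\chi_j) = 0$ and
$h_j := \val_\tau(\ell_j) = \val_\tau(\ell_j') > 0$.  Thus the two
residues are equal, and $w := \val_\tau(x)$ lies in~$B^\perp$.

The monomials $x^u$ with $u \in L_B$ are units at~$y$, and their values
there single out a layer $C$ of~$B$.  Their expansions along~$C$ are
valid in the completed local ring at~$y$, because a root of a unit is
determined by its value at~$y$.  Distinct monomials in the $\ell_j$ and
the $z$'s have distinct values under $\val_\tau$, since the residue is
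nonzero.  Hence $\val_\tau = \val_{C,w,h}$.  The value group is freely
generated both by the $\tau_i$ and by the values of the $\ell_j$ and the
$z$'s.  So the residues are $\pm 1$, their product is~$1$, and the
linear map $\tau \mapsto (w,h)$ is unimodular.  Moreover, $\eta_B$
generates $\Omega_Y^n(\log D)$ at~$y$, and
$dx = \pm d(B)^{-1}x_1 \cdots x_n\prod_{j \in B}(\ell_j/\chi_j)\,\eta_B$.
Therefore $\<\nu,\tau\> = |w| + |h|$.

Conversely, fix $C$ and $(w,h)$ such that the values of the $\ell_j$ for
$j \in B$ and the $z$'s are linearly independent over~$\QQ$.  At the
center of $\val_{C,w,h}$ on~$Y$, each of these $n$ functions is a unit
times a monomial in the~$t_i$.  So the center is a corner~$y$, the
values $\tau_i$ of the $t_i$ are independent over~$\QQ$, and
$\val_{C,w,h} = \val_\tau$.  Both residues at~$y$ are nonzero, and
$y \in Y_X$ if and only if $w \geq 0$.

Thus, up to null sets, the cones of the corners in $Y_X$ with nonzero
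residues tile the disjoint union over $C$ of the regions
$\{w \in B^\perp,\ w \geq 0,\ h > 0\}$, preserving measure.  Now apply
Proposition~\ref{p:layers}.
\end{proof}

The second representative of $\omega$ is not logarithmic, but it is well
behaved on~$X$.

\begin{prop}\label{p:regular}
The form $\omega$ is cohomologous to a finite sum
$\sum_{\gamma \in \NN^\cA}\alpha^\gamma\omega_\gamma$ in which each
$\omega_\gamma \in \Omega^n(U)$ is regular on $X$ outside the
hypersurfaces $\{f_a = 0\}$ with $\gamma_a > 0$.
\end{prop}
\begin{proof}
For $1 \leq k \leq n$, consider the operator
\[
  \Theta_k = x_k\Big(\partial_k - \sum_{j \in E}\alpha_j
  \frac{\partial_k f_j}{f_j}\Big), \qquad
  \partial_k = \partial/\partial x_k.
\]
These operators commute, being the conjugates of the $x_k\partial_k$ by
$\prod_{j \in E} f_j^{\alpha_j}$.  We claim that $\Theta_k Q$ vanishes
to order at least $2$ along $x_k = 0$.

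Let $E_0$ and $E_1$ be the sets of $j \in E$ for which the
$k^{\rm th}$ entry of $u_j$ has absolute value $0$ and~$1$,
respectively.  For $j \in E_0$, neither $Q_j$ nor $f_j$ involves~$x_k$.
For $j \notin E_0 \cup E_1$, the functions $Q_j$, $\partial_kQ_j$, and
$\partial_k f_j$ vanish on $x_k = 0$.  For $j \in E_1$, write
$f_j = m + m'$, where the term $m'$ is divisible by~$x_k$.  Then
$Q_j = \alpha_j mm'/f_j^2$.  So on $x_k = 0$ we have $Q_j = 0$ and
$\partial_kQ_j = \alpha_j(\partial_k m')/m = \alpha_j\partial_k f_j/f_j$.

If $B \subseteq E_0$ is independent and $j \in E_1$, then $B \cup \{j\}$
is independent and $d(B \cup \{j\}) = d(B)$.  Indeed,
$\ZZ^n/\ZZ u_j$ is isomorphic to the coordinate sublattice omitting the
$k^{\rm th}$ coordinate, which contains the vectors indexed by~$B$.
Hence, on $x_k = 0$,
\[
  \partial_k Q = \sum_{B \subseteq E_0}\sum_{j \in E_1} d(B)^2\,
  \partial_kQ_j\prod_{j' \in B}Q_{j'}
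  = Q\sum_{j \in E}\alpha_j\frac{\partial_k f_j}{f_j}.
\]
This proves the claim.

Write $\kappa_0 = dx/(x_1 \cdots x_n)^2$.  For $\varphi \in \cO(U)
\otimes R$, applying $d - \dlog F\wedge$ to the contraction of
$\varphi\kappa_0$ with $x_k\partial_k$ gives
$\big((\Theta_k - \alpha_k - 1)\varphi\big)\kappa_0$.  So $\omega$ is
cohomologous to
\[
  \Big(\prod_{k=1}^n(\Theta_k - \alpha_k)\,Q\Big)\kappa_0
  = \sum_{K \subseteq \{1,\ldots,n\}}\ \prod_{k \in K}(-\alpha_k)\,
  \Big(\prod_{k \notin K}\Theta_k\, Q\Big)\kappa_0.
\]
The $\CC[x]$-algebra generated by the elements $\alpha_j/f_j^e$, for
$j \in E$ and $e \geq 0$, contains $Q$ and is preserved by
each~$\Theta_k$.  So the coefficient of $\alpha^\gamma$ has a pole along
$f_j = 0$ only if $\gamma_j > 0$.  By the claim and commutativity,
$\prod_{k \notin K}\Theta_k\,Q$ is divisible by $x_k^2$ for each
$k \notin K$.  So that coefficient has a pole along $x_k = 0$ only if
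$\gamma_k > 0$.
\end{proof}

\section{Twisted residues with tropical coefficients}\label{s:residues}

This section constructs the integral.  Sheaves are taken in the Zariski
topology of~$Y$.  Let $\alpha_{[i]} = \sum_a \ord_i(f_a)\alpha_a \in R$
be the residue of $\dlog F$ along~$D_i$.

For each $\sigma$, let $\cE_\sigma$ be the space of linear maps
$\Psi : R \to C^\infty(C_\sigma)$, written $P \mapsto \Psi_P$, such that
\[
  \Psi_{\alpha_{[i]}P} = -\partial\Psi_P/\partial\tau_i
  \qquad\text{for all } i \in \sigma.
\]
It is an $R$-module by $(P'\Psi)_P = \Psi_{PP'}$.  Restriction to faces
of the cones makes these modules into a sheaf~$\cE$.  A section over an
open set is a compatible family indexed by the irreducible components of
the $D_\sigma^\circ$ meeting that set, and the stalk at~$y$ is
$\cE_{\sigma(y)}$.  A smooth function $\Psi$ on~$V$ gives a global
section, by $\Psi_P(\tau) = (P\Psi)(v(\tau))$.  The sheaves
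$\Omega_Y^\bullet(*D) \otimes_\CC \cE$ form a complex under
\[
  \nabla(\xi \otimes \Psi) = d\xi \otimes \Psi
  + \sum_a \dlog f_a \wedge \xi \otimes \alpha_a\Psi.
\]

\begin{defn}\label{d:system}
A \emph{system} $G$ is a family of $R$-submodules
$G_\sigma^\kappa \subseteq \cE_\sigma$, for $\kappa \in \ZZ^\sigma$,
that increases with~$\kappa$, and such that restriction to a face
$C_{\sigma'}$ maps $G_\sigma^\kappa$ into
$G_{\sigma'}^{\kappa|\sigma'}$.  It defines a subcomplex $\cC(G)$ of
$\Omega_Y^\bullet(*D) \otimes \cE$ whose stalk at a point
$y \in D_\sigma^\circ$ is
\[
  \sum_{\kappa \in \ZZ^\sigma} t^\kappa\,\Omega_Y^\bullet(\log D)_y
  \otimes G_\sigma^\kappa.
\]
For a vector $M = (M_i)$ of integers, $\cC(G)_{\geq M}$ is the subcomplex
obtained by summing only over $\kappa \geq M|_\sigma$.
\end{defn}

The next lemma is the usual comparison of logarithmic complexes
\cite{EV}, with coefficients.

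\begin{lemma}\label{l:qis}
Suppose that $\alpha_{[i]} + \kappa_i$ acts bijectively on
$G_\sigma^\kappa$ whenever $i \in \sigma$ and $\kappa_i < M_i$.  Then the
inclusion $\cC(G)_{\geq M} \subseteq \cC(G)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Work in the stalk at $y \in D_\sigma^\circ$.  It suffices to show that if
$M' \leq M$ and $M'_i < M_i$, then the quotient of $\cC(G)_{\geq M'}$ by
the subcomplex obtained by raising $M'_i$ by one is acyclic.  Since
$\cO_{Y,y}$ is flat over $\CC[t_\sigma]$, this quotient is
\[
  \Omega_Y^\bullet(\log D)_y \otimes_{\CC[t_\sigma]}
  \bigoplus_{\kappa \geq M',\ \kappa_i = M'_i} t^\kappa G_\sigma^\kappa.
\]
Complete $t_\sigma$ to local coordinates, and let $\iota_i$ be
contraction with $t_i\,\partial/\partial t_i$.  On the quotient,
$\nabla\iota_i + \iota_i\nabla$ acts as $\alpha_{[i]} + M'_i$.  This map
is bijective and homotopic to zero, so the quotient is acyclic.
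\end{proof}

We use the following systems.  For a set $J$ of components of~$D$, let
$G[J]_\sigma^\kappa$ consist of those $\Psi \in \cE_\sigma$ such that
\begin{enumerate}
\item every function $\Psi_P$ is bounded, and
\item $\tau_i$ is bounded on the union of the supports of the $\Psi_P$,
  for each $i \in \sigma$ with $\kappa_i < 0$, and for each
  $i \in \sigma \smallsetminus J$ with $\kappa_i = 0$.
\end{enumerate}
Unless $\kappa_i = 0$ and $i \in J$, the operator
$\alpha_{[i]} + \kappa_i$ is bijective on $G[J]_\sigma^\kappa$, with
inverse
\begin{equation}\label{eq:inverse}
  \big((\alpha_{[i]} + \kappa_i)^{-1}\Psi\big)_P(\tau)
  = \int_0^\infty \Psi_P(\tau + \theta\mathbf{e}_i)\,
  e^{-\kappa_i\theta}\,d\theta.
\end{equation}
It is injective because a nonzero multiple of $e^{\kappa_i\tau_i}$
violates~(1) if $\kappa_i > 0$, and violates~(2) otherwise.  Put
$G = G[\varnothing]$ and $\cC = \cC(G)$.  Lemma~\ref{l:qis} applies to
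$\cC$ for every~$M$.

Let $\eta = \sum_\gamma \alpha^\gamma\eta_\gamma \in \Omega^n(U) \otimes R$.
Choose $M$ with $\ord_i(\eta_\gamma) \geq -M_i$ for all $i$
and~$\gamma$.  The formula
\begin{equation}\label{eq:pair}
  \varphi \otimes \Psi \ \longmapsto\
  \sum_\gamma \Psi_{\alpha^\gamma}(0)\,\varphi\,\eta_\gamma
\end{equation}
in degree~$0$, and the zero map in higher degrees, define a morphism of
complexes $\cC_{\geq M} \to \Omega_Y^n$, with the target placed in
degree~$0$.  Serre duality then gives a linear functional
\[
  \Lambda_\eta : \HH^n(Y,\cC) \cong \HH^n(Y,\cC_{\geq M})
  \longrightarrow H^n(Y,\Omega_Y^n) = \CC.
\]
It is independent of~$M$.  We apply it to global sections of $\cC^n$
through their hypercohomology classes.  By construction,
$\Lambda_{P\eta}(\Xi) = \Lambda_\eta(P\,\Xi)$ for $P \in R$.

\begin{lemma}\label{l:cohomologous}
Cohomologous forms define the same functional.
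\end{lemma}
\begin{proof}
Let $\eta = d\beta - \dlog F \wedge \beta$, and take $M$ large.  Write
$\<\xi \otimes \Psi,\beta\> = \sum_\gamma \Psi_{\alpha^\gamma}(0)\,
\xi \wedge \beta_\gamma$, which is a regular form when
$\xi \otimes \Psi$ lies in $\cC_{\geq M}$.  For a section $\Xi$ of
degree~$0$ we have $d\<\Xi,\beta\> = \<\nabla\Xi,\beta\> + \<\Xi,\eta\>$.
So the morphism $\cC_{\geq M} \to \Omega_Y^\bullet[n]$ induced
by~(\ref{eq:pair}) is homotopic to zero.  Since
$H^n(Y,\Omega_Y^n) \to \HH^{2n}(Y,\Omega_Y^\bullet)$ is an isomorphism,
$\Lambda_\eta = 0$.
\end{proof}

By Proposition~\ref{p:log}, the functional $\Lambda_\omega$ can be
computed with $M_i = \nu_i + 1$.  This has two consequences.

\begin{lemma}\label{l:vanish}
Let $S$ be the system in which $S_\sigma^\kappa$ consists of those
$\Psi \in G_\sigma^\kappa$ such that every $\Psi_P$ vanishes on
$\{\tau \mid \<\kappa - \nu,\tau\> \leq 0\}$.  Then $\Lambda_\omega$
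vanishes on global sections of $\cC(S)^n$.
\end{lemma}
\begin{proof}
If $\kappa_i \leq \nu_i$, then the set
$\{\<\kappa - \nu,\tau\> \leq 0\}$ is stable under increasing~$\tau_i$,
so~(\ref{eq:inverse}) preserves $S_\sigma^\kappa$.  By
Lemma~\ref{l:qis}, every class in $\HH^n(Y,\cC(S))$ comes from
$\cC(S)_{\geq \nu+1}$.  The map~(\ref{eq:pair}) is zero on this complex,
because every element of $S_\sigma^\kappa$ vanishes at $\tau = 0$.
\end{proof}

\begin{lemma}\label{l:evaluate}
Let $\Psi$ be a tame function whose germ in $\cE$ is zero at every point
outside~$Y_X$.  Then $\Lambda_\omega(dx \otimes \Psi) = \pm\cZ(\Psi)$,
with a sign depending only on~$n$.
\end{lemma}
\begin{proof}
This is the residue computation of \cite{CM,Mat} in our setting.  Let
$\cL \subseteq \cC$ be the subcomplex with stalks
$t^\nu\Omega_Y^\bullet(\log D)_y \otimes G_\sigma^\nu$.  Then
$\Xi = dx \otimes \Psi$ is a global section of $\cL^n$.  The subcomplex
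$\cL(-D)$ lies in $\cC_{\geq \nu+1}$ and is resolved by
\begin{equation}\label{eq:resolution}
  \cL \to \bigoplus_{|\sigma| = 1}\cL|_{D_\sigma} \to \cdots \to
  \bigoplus_{|\sigma| = n}\cL|_{D_\sigma}.
\end{equation}
On $\cL|_{D_\sigma}$, the contractions $\iota_i$ for $i \in \sigma$ are
independent of coordinates.  They anticommute, and
$\nabla\iota_i + \iota_i\nabla = \alpha_{[i]} + \nu_i$.  Put
$H_i = (\alpha_{[i]} + \nu_i)^{-1}\iota_i$, and for
$\sigma = \{i_1 < \cdots < i_e\}$ put
$\Xi_\sigma = H_{i_e} \cdots H_{i_1}\Xi|_{D_\sigma}$.  Then
\[
  \nabla\Xi_\sigma = \sum_{c=1}^e (-1)^{e-c}\,
  \Xi_{\sigma \smallsetminus i_c}|_{D_\sigma}.
\]
So, with signs depending only on $|\sigma|$, the $\Xi_\sigma$ form a
cocycle in the total complex of~(\ref{eq:resolution}).  Its class in
$\HH^n(Y,\cL(-D))$ lifts that of~$\Xi$.  Its components of form degree
zero lie at the corners.

The map~(\ref{eq:pair}) for $\omega$ sends the part
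of~(\ref{eq:resolution}) of form degree zero to the resolution of
$\Omega_Y^n$ by the sheaves $\Omega_Y^n(\log D)|_{D_\sigma}$.  In that
resolution, the trace of a cocycle supported at the corners is the sum
of its iterated residues, up to a sign depending only on~$n$.  The
residue at a corner~$y$ is the value at $\tau = 0$ of
$r_y\prod_{i \in \sigma(y)}(\alpha_{[i]} + \nu_i)^{-1}\Psi$.
By~(\ref{eq:inverse}), this is
$\int_{C_{\sigma(y)}}(r_y\Psi)(v(\tau))\,e^{-\<\nu,\tau\>}d\tau$.
Proposition~\ref{p:log} finishes the proof.
\end{proof}

\section{Bernstein--Sato polynomials}\label{s:main}

Let $\partial_k$ act on the algebra $\cO(U) \otimes C^\infty(V)$ as the
derivation
\[
  \partial_k(\varphi \otimes \Psi) = \partial_k\varphi \otimes \Psi
  + \sum_a \varphi\,\frac{\partial_k f_a}{f_a} \otimes \alpha_a\Psi.
\]

\begin{defn}\label{d:test}
A \emph{test term} is an element
\begin{equation}\label{eq:test}
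  \Phi = \varphi\prod_{l=1}^{r+n} g_l^{c_l} \otimes
  \prod_{l=1}^{r+n}\psi_l\big(v(g_l)\big),
\end{equation}
where $\varphi \in \CC[x]$ and $c_l \in \ZZ$, and each $\psi_l$ is a
smooth function on~$\RR$ with compactly supported derivative.  We
require that $\psi_l$ have compact support if $c_l < 0$, and that its
support lie in $(0,\infty)$ if $l > r$.
\end{defn}

The span of the test terms is closed under multiplication by $\CC[x]$
and under the action of $R$ on the second factor.  It is also closed
under each~$\partial_k$, because
\[
  \partial_k\big(g_l^c \otimes \psi(v(g_l))\big)
  = (\partial_k g_l)\,g_l^{c-1} \otimes (c\psi - \psi')(v(g_l)),
\]
and $c\psi - \psi'$ has compact support when $c = 0$ or when $\psi$ does.

If $y \notin \pi^{-1}(p)$, then $1/(x_k - p_k)$ is regular at~$y$ for
some~$k$.  In that case $v(g_{r+k}) \leq 0$ on $C_{\sigma(y)}$, so every
test term has zero germ at~$y$.  At the remaining points, all the orders
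$\ord_i(f_a)$ are nonnegative, so the following holds.
\begin{equation}\label{eq:bounded}
  \parbox{.8\textwidth}{If $\psi_l$ has compact support and
  $\ord_i(g_l) > 0$, then $\tau_i$ is bounded on the support of the
  second factor of~$\Phi$.}
\end{equation}
In particular, $\tau_i$ is bounded on that support whenever
$\ord_i(\prod_l g_l^{c_l}) < 0$.  Hence $\Phi\,dx$ is a global section
of~$\cC^n$.  We set $\int\Phi = \pm\Lambda_\omega(\Phi\,dx)$, with the
sign from Lemma~\ref{l:evaluate}, and extend linearly.

\begin{prop}\label{p:integral}
Let $\Phi$ be a test term as in~(\ref{eq:test}), with second
factor~$\Psi$.
\begin{enumerate}
\item If $\Phi = 1 \otimes \Psi$, then $\int\Phi = \cZ(\Psi)$.
\item If $\sum_l c_l\,v(g_l) > 0$ on the support of~$\Psi$, then
  $\int\Phi = 0$.
\item $\int\partial_k\Phi = 0$ for $1 \leq k \leq n$.
\end{enumerate}
\end{prop}
\begin{proof}
Item~1 is Lemma~\ref{l:evaluate}.  Item~2 is Lemma~\ref{l:vanish}, with
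$\kappa_i = \nu_i + \ord_i(\prod_l g_l^{c_l})$.

For item~3, Proposition~\ref{p:regular} and Lemma~\ref{l:cohomologous}
give
\[
  \Lambda_\omega(\partial_k\Phi\,dx) = \sum_\gamma
  \Lambda_{\omega_\gamma}\big(\partial_k(\alpha^\gamma\Phi)\,dx\big).
\]
Fix $\gamma$.  The operator $\alpha_a$ differentiates only those factors
$\psi_l$ with $e_{la} > 0$.  So $\alpha^\gamma\Phi$ is a sum of test
terms $\Phi'$ with the following property: for each $a$ with
$\gamma_a > 0$, there is an $l$ with $e_{la} > 0$ for which the
corresponding factor has compact support.

Let $J$ be the set of components $D_i$ that meet $Y_X$ and satisfy
$\ord_i(f_a) = 0$ whenever $\gamma_a > 0$.  The generic point of such a
component maps into the open subset of $X$ where $\omega_\gamma$ is
regular, so $\ord_i(\omega_\gamma) \geq 0$.  We may therefore compute
$\Lambda_{\omega_\gamma}$ with a vector $M$ having $M_i = 0$ for
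$i \in J$.  For this~$M$, Lemma~\ref{l:qis} also applies to the larger
system~$G[J]$.  So~(\ref{eq:pair}) extends $\Lambda_{\omega_\gamma}$ to
a functional on $\HH^n(Y,\cC(G[J]))$.

Let $\xi_k$ be the contraction of $dx$ with $\partial_k$.  It is a closed
form, regular on~$Y_X$.  By~(\ref{eq:bounded}), the coordinate $\tau_i$
is bounded on the support of the second factor of $\Phi'$ whenever
$i \notin J$ or $\ord_i(\prod_l g_l^{c_l}) < 0$.  Thus $\Phi'\xi_k$ is a
global section of $\cC(G[J])^{n-1}$.  Since
$\partial_k\Phi'\,dx = \nabla(\Phi'\xi_k)$, its class in
$\HH^n(Y,\cC(G[J]))$ is zero.
\end{proof}

Recall the definition of $b_{I,p}$ from \cite{BMS}.  Write
$\sss = (s_1,\ldots,s_r)$ and $g^\sss = g_1^{s_1} \cdots g_r^{s_r}$, and
let $\cD_p$ be the ring of differential operators with coefficients in
$\cO_{X,p}$.  Then $b_{I,p}$ is the monic polynomial $b$ of least degree
such that
\begin{equation}\label{eq:BS}
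  b(s_1 + \cdots + s_r)\,g^\sss \in \sum_{c \in \ZZ^r,\ |c| = 1}
  \cD_p[\sss] \cdot \prod_{c_l < 0}\binom{s_l}{-c_l}\,g^{\sss + c}.
\end{equation}

\begin{theorem}\label{t:main}
Let $I \subseteq \CC[x_1,\ldots,x_n]$ be a nonzero ideal generated by
products of binomials, and let $p \in \CC^n$.  Then
$b_{I,p}(s)\,Z_{I,p}(s)$ is a polynomial.  That is, every pole of
$Z_{I,p}$ of order~$e$ is a root of $b_{I,p}$ of multiplicity at
least~$e$.
\end{theorem}
\begin{proof}
Write $b = b_{I,p}$.  Clearing denominators in~(\ref{eq:BS}) gives a
polynomial $\theta \in \CC[x]$ with $\theta(p) \neq 0$, and an equation
\begin{equation}\label{eq:cleared}
  \theta\,b(s_1 + \cdots + s_r)\,g^\sss = \text{a finite sum of terms }
  P\big(B(\sss)\,g^c\,g^\sss\big).
\end{equation}
In each term, $P$ is a differential operator with polynomial
coefficients, $|c| = 1$, and the polynomial $B(\sss)$ is divisible by
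$s_l$ whenever $c_l < 0$.

Fix a smooth function $\rho : \RR \to [0,1]$ that is $0$ on
$(-\infty,1]$ and $1$ on $[2,\infty)$, and put
$\rho_\eps(t) = \rho(t/\eps)$.  For $m > 0$, define
\[
  \psi_m(y_1,\ldots,y_r) = \prod_{l \leq r}\rho_\eps(y_l - m)
  \qquad\text{and}\qquad
  \Psi_p = \prod_{l > r}\rho_\eps\big(v(g_l)\big).
\]
Consider the map $\cO(U)[\sss]\,g^\sss \to \cO(U) \otimes C^\infty(V)$
given by
\begin{equation}\label{eq:subst}
  \varphi\,B(\sss)\,g^\sss \ \longmapsto\ \varphi \otimes
  \big(B(-\partial/\partial y)\psi_m\big)\big(v(g_1),\ldots,v(g_r)\big).
\end{equation}
It commutes with each $\partial_k$, by the chain rule.  Under this map
$s_1 + \cdots + s_r$ acts as $d/dm$.  Apply~(\ref{eq:subst})
to~(\ref{eq:cleared}), multiply by $1 \otimes \Psi_p$, and apply~$\int$.

On the left, write $\theta = \theta(p) + \sum_k \theta_k\,g_{r+k}$ with
$\theta_k \in \CC[x]$.  The terms with $g_{r+k}$ integrate to zero by
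Proposition~\ref{p:integral}.2, since $v(g_{r+k}) \geq \eps$ on the
support of~$\Psi_p$.  By Proposition~\ref{p:integral}.1, what remains is
\[
  \theta(p)\,b(d/dm)\,\Omega_\eps(m), \qquad\text{where }\
  \Omega_\eps(m) = \cZ\big(\Psi_p \cdot \psi_m(v(g_1),\ldots,v(g_r))\big).
\]

On the right, let $\Phi_c$ be the image of $B(\sss)g^cg^\sss$
under~(\ref{eq:subst}).  In $\Phi_c$, the $l^{\rm th}$ factor of
$\psi_m$ has been differentiated whenever $c_l < 0$.  So any derivative
of $1 \otimes \Psi_p$ times any derivative of $\Phi_c$ is a sum of test
terms.  Proposition~\ref{p:integral}.3 therefore lets us integrate by
parts:
\[
  \int(1 \otimes \Psi_p)\cdot P\Phi_c
  = \int\big(P^*(1 \otimes \Psi_p)\big)\cdot\Phi_c,
\]
where $P^*$ is the formal adjoint.  The last integrand is a sum of test
terms whose exponents $(c_1,\ldots,c_{r+n})$ lie in a finite set
independent of $\eps$ and~$m$, and satisfy $c_1 + \cdots + c_r = 1$.
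Put $m_l = m$ for $l \leq r$ and $m_l = 0$ for $l > r$.  On the support
of such a term, $v(g_l) \geq m_l$ for all~$l$, and
$v(g_l) \leq m_l + 2\eps$ when $c_l < 0$.  Hence
$\sum_l c_l\,v(g_l) \geq m - C\eps$ there, for a constant $C$
independent of $\eps$ and~$m$.  By Proposition~\ref{p:integral}.2, the
right side vanishes for $m > C\eps$.  We have shown that
\begin{equation}\label{eq:ode}
  b(d/dm)\,\Omega_\eps(m) = 0 \qquad\text{for } m > C\eps.
\end{equation}

Now let $\eps \to 0$.  On the interior of a finite cone~$C_\sigma$, the
function $\Psi_p$ tends to $1$ if $\sigma$ is over~$p$, and is $0$
otherwise.  Also $\min_{l \leq r}v(g_l) = \<N,\tau\>$ on that cone,
because $I$ is locally generated on $Y_X$ by one of the~$g_l$.  So the
functions $\Omega_\eps$ converge boundedly to
\[
  \Omega(m) = \sum_{\sigma \text{ over } p}\Eu(D_\sigma^\circ)
  \int_{\tau \in C_\sigma,\ \<N,\tau\> > m}e^{-\<\nu,\tau\>}\,d\tau.
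\]
By~(\ref{eq:ode}), we have $b(d/dm)\Omega = 0$ on $(0,\infty)$ as a
distribution.  Thus $\Omega$ agrees almost everywhere with an
exponential polynomial annihilated by $b(d/dm)$, and so $b(s)$ times its
Laplace transform is a polynomial.  Finally, (\ref{eq:Z}) and Fubini's
theorem give
\[
  Z_{I,p}(s) = Z_{I,p}(0) - s\int_0^\infty e^{-sm}\,\Omega(m)\,dm
\]
for $s > 0$.  The theorem follows.
\end{proof}

The \emph{Bernstein--Sato ideal} $B_{g,p}$ of the tuple
$g = (g_1,\ldots,g_r)$ consists of the polynomials $b(\sss)$ such that
$b(\sss)g^\sss \in \cD_p[\sss] \cdot g_1 \cdots g_r\,g^\sss$.

\begin{theorem}\label{t:multi}
Let $g_1,\ldots,g_r$ be nonzero products of binomials, and let
$p \in \CC^n$.  Then $b(\sss)\,Z_{g,p}(\sss)$ is a polynomial for every
$b \in B_{g,p}$.  In particular, the polar locus of $Z_{g,p}$ lies in
the zero set of~$B_{g,p}$.
\end{theorem}
\begin{proof}
Let $\mu$ be the image of the finite signed measure
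$\sum_{\sigma \text{ over } p}\Eu(D_\sigma^\circ)\,
e^{-\<\nu,\tau\>}d\tau$ under $(v(g_1),\ldots,v(g_r))$.  It is supported
in $\RR_{\geq 0}^r$, and its Laplace transform is $Z_{g,p}$.

Repeat the previous proof with $c = (1,\ldots,1)$, replacing $\psi_m$ by
any product $\psi(y) = \prod_l\psi_l(y_l)$ of smooth functions whose
support is compact and contained in the half-space $\sum_l y_l > 0$.
For small $\eps$, every term on the right vanishes by
Proposition~\ref{p:integral}.2.  Letting $\eps \to 0$ gives
$\int b(-\partial/\partial y)\psi\,d\mu = 0$.  Such products span a
dense subspace of the test functions on the half-space.  So the
distribution $b(\partial/\partial y)\mu$ is supported at the origin, and
its Laplace transform $b(\sss)Z_{g,p}(\sss)$ is a polynomial.
\end{proof}

\section{Consequences, examples, and open problems}\label{s:examples}

The global zeta function $Z_I$ is defined by summing~(\ref{eq:Z}) over
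all finite~$\sigma$.  The global Bernstein--Sato polynomial $b_I$ is the
least common multiple of the local ones.

\begin{cor}
Let $I$ be a nonzero ideal generated by products of binomials.  Then
$b_I(s)Z_I(s)$ is a polynomial.  For every pole $s_0$ of $Z_I$ or of
some $Z_{I,p}$, the number $e^{2\pi i s_0}$ is an eigenvalue of the
Verdier monodromy of~$I$.
\end{cor}
\begin{proof}
The function $Z_I$ is the integral of $p \mapsto Z_{I,p}$ with respect
to Euler characteristic, so it is an integer combination of finitely
many local zeta functions.  This gives the first statement.  The
exponentials of the roots of $b_I$ are eigenvalues of Verdier monodromy
by \cite[Section~2]{BMS}.
\end{proof}

Proposition~\ref{p:layers} also makes the zeta function explicit.  Apply
it to a tame function that agrees with $\exp(-\sum_l s_l\,v(g_l))$ near
the nonnegative orthant, where $s_l \geq 0$.  The global multivariable
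zeta function is then
\begin{equation}\label{eq:explicit}
  \sum_{B,C}\ \prod_{j \in B}\Big(-\sum_{l \leq r} e_{lj}s_l\Big)
  \int\!\!\!\int \exp\Big(-|w| - |h|
  - \sum_{l \leq r} s_l\val_{C,w,h}(g_l)\Big)\,dh\,dw,
\end{equation}
with the piecewise linear exponent given by~(\ref{eq:val}).

\begin{example}\label{ex:line}
For $g = x_1 - x_2$, the two terms of~(\ref{eq:explicit}) are
\[
  \frac{2}{s+2} \quad (B = \varnothing) \qquad\text{and}\qquad
  \frac{-s}{(s+1)(s+2)} \quad (|B| = 1).
\]
Their sum is $1/(s+1)$.  The candidate pole $-2$ is not a root of
$b_g = s+1$, and it cancels only when both terms of $Q$ are present.
This is the simplest instance of Proposition~\ref{p:regular}.
\end{example}

\begin{example}\label{ex:cycle}
The ideal $\<x_1 - x_2,\ x_2 - x_3,\ x_3 - \lambda x_1\>$ has zeta
function $2/(s+2)$ at the origin if $\lambda = 1$, and $3/(s+3)$
otherwise.  So the exponents of the generators do not determine the
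poles.  In Proposition~\ref{p:layers}, the coefficients enter only
through the question of which $\ell_j$ vanish on which layers.
\end{example}

\begin{example}
The $2 \times 2$ minors of a generic $2 \times 3$ matrix generate a
toric ideal with $b_{I,0}(s) = (s+2)(s+3)$ \cite{LRWW}.  Blowing up the
origin and then the strict transform gives
$Z_{I,0}(s) = 6/((s+2)(s+3))$.  Here the denominator is the whole
Bernstein--Sato polynomial.
\end{example}

\begin{example}
At the point $(1,\ldots,1)$, the product $\prod_j(x^{u_j} - 1)^{m_j}$ is
analytically equivalent, up to a unit, to $\prod_j(u_j \cdot y)^{m_j}$,
by the substitution $x_k = e^{y_k}$.  So Theorem~\ref{t:main} contains
the strong monodromy conjecture for central arrangements defined
over~$\QQ$.  Arbitrary complex arrangements are treated in \cite{DY,Wu}.
\end{example}

Two problems remain.  The first is to prove the $p$-adic and motivic
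analogues of Theorem~\ref{t:main}.  Formula~(\ref{eq:mu}) is exact away
from ties, before the limit $q \to 1$, so what is needed is a
$q$-analogue of~$\omega$.  The second is to find other classes of ideals
that carry such a form.  Sections~\ref{s:residues} and~\ref{s:main} use
the binomial hypothesis only through Propositions~\ref{p:log}
and~\ref{p:regular}.  Any tuple of polynomials admitting a form with
those two properties therefore satisfies the conclusions of
Theorems~\ref{t:main} and~\ref{t:multi}.

\end{document}
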